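\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\W{\mathbb W}
\def\K{\mathbb K}
\def\cO{\mathcal O}
\def\m{\mathfrak m}
\def\MU{\mathit{MU}}
\def\ML{\mathit{ML}}
\def\MSU{\mathit{MSU}}
\def\BP{\mathit{BP}}
\def\Sp{\mathit{Sp}}
\def\vp{\varpi}
\def\vb{\overline\varpi}
\def\Rh{\widehat R}
\def\ge{\geqslant}
\def\le{\leqslant}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
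\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Theta genera of arbitrary height]{Theta genera of arbitrary height and the $c_1$-spherical bordism theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ we construct a genus of chromatic height $n$ at the prime~$2$ which is induced by a map of $E_\infty$ ring spectra and whose values are automorphic forms for $U(n-1,1)$. It is defined on the Thom spectrum of $\Sp/U$, and its characteristic series is obtained by restricting the Riemann theta function to a line. This gives an analogue of the elliptic genera at all higher heights. We also prove that every $SU$-bilinear multiplication on the $c_1$-spherical bordism theory $W$ lifts to an $E_\infty$ structure at the prime~$2$, so that the theta genera are defined on~$W$, and that none of them lifts at the prime~$3$.
\end{abstract}

\maketitle

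\section*{Introduction}

A \emph{complex orientation} of a ring spectrum $E$ is a multiplicative map $\MU\to E$ from the complex bordism spectrum. On homotopy groups it gives a \emph{genus} $\MU_*\to E_*$. If $E_*$ has no torsion, the genus is described by its \emph{Hirzebruch series} $Q(t)$: it sends a manifold $M$ with Chern roots $t_i$ to $\langle\prod Q(t_i),[M]\rangle$. The spectrum $\MU$ is an $E_\infty$ ring, and we call an orientation \emph{strict} if it is a map of $E_\infty$ rings. The same terms apply to other Thom spectra.

Strictness forces a genus to commute with power operations, and the classical strict genera come from special functions. At chromatic height~$1$ these are the Todd and $\widehat A$ genera. At height~$2$ there is the Witten genus, which comes from the Weierstrass $\sigma$-function and takes values in modular forms~\cite{ahs,ahr}.

At heights $n\ge3$ two halves of this picture have been available separately. Ando~\cite{ando} and Zhu~\cite{zhu} classified the $H_\infty$ orientations of Lubin--Tate spectra, and Burklund, Schlank and Yuan~\cite{bsy} proved that strict orientations exist. These results do not identify the values of the genera. On the other hand, Behrens and Lawson~\cite{be-la} showed that at height $n$ the role of modular forms is played by automorphic forms for $U(n-1,1)$, or \emph{Picard modular forms}. Von Bodecker and Thyssen~\cite{bo-th} constructed genera with values in such forms for $n\le3$ at certain odd primes; their results do not concern power operations. We know of no example in the literature of a strict genus of height $n\ge3$ with automorphic values. We construct one for every such~$n$.

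Its source is the Thom spectrum $\ML$ of the infinite loop map $\Sp/U\to BU$, the fibre of $BU\to B\Sp$. Since $\Sp/U$ is the stable complex Lagrangian Grassmannian, we call this theory \emph{Lagrangian bordism}. At the prime~$2$ it is complex orientable, and it is a core of the $E_\infty$ ring $\MU$ in the sense of~\cite{hkm}, see also~\cite{bgr}.

Consider principally polarised abelian $n$-folds with an action of $\Z[\frac{1+\sqrt{-7}}2]$ of signature $(1,n-1)$. Their Lie algebras contain a distinguished line. The $(k-1)$-st derivative of the canonical theta function along this line is a Picard modular form $\vartheta_k$ of weight~$k$. The following is our main result, proved as Theorem~\ref{main}.

\begin{theorem*}
For every $n\ge3$ there is a map of $E_\infty$ rings $\varTheta\colon\ML\to E$ to a Lubin--Tate spectrum of height $n$ at the prime~$2$ such that
\[
  \varTheta[M]=\Bigl\langle\exp\Bigl(\frac12\sum_{k\text{ odd}}\varOmega_k\,\vartheta_k\,\ch_k(\mathcal TM)\Bigr),[M]\Bigr\rangle ,
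\]
where the constants $\varOmega_k$ are units in the Witt vectors of\/ $\overline\F_2$. Thus the genus of a $2m$-manifold is a Picard modular form of weight~$m$. The map $\varTheta$ extends to a strict orientation $\MU\to E$.
\end{theorem*}

In Section~\ref{ltsect} we reduce the construction of a strict orientation to that of a differential form on the Lubin--Tate formal group satisfying a distribution relation (Theorem~\ref{crit}). The topological inputs are Ando's description of power operations and the chromatic Nullstellensatz of~\cite{bsy}.

In Section~\ref{thsect} we prove that the theta function satisfies this relation up to an automorphism of the formal group (Theorem~\ref{dist}). The tools are Mumford's theta groups~\cite{mumf}. The arithmetic of canonical theta functions goes back to Shimura~\cite{shim}, and their restrictions to formal groups at ordinary primes were studied by Norman~\cite{norm} and by Bannai and Kobayashi~\cite{ba-ko}.

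In Section~\ref{gensect} we remove the automorphism by convolution with a $2$-adic measure, in the spirit of Yager~\cite{yage}, and obtain the genus. One consequence is that strict genera on $\MU$ with nonzero kernel exist at every height $n\ge3$ at the prime~$2$ (Corollary~\ref{kernel}). We then turn to the $c_1$-spherical bordism theory~$W$. Chernykh and Panov~\cite{ch-pa} classified its $SU$-bilinear multiplications in the homotopy category. We show that at the prime~$2$ each of them lifts to an $E_\infty$ structure having $\ML$ as a retract (Theorem~\ref{Wthm}), while at the prime~$3$ none of them lifts (Proposition~\ref{three}).

Two limitations should be noted. We identify only the odd part of $\log Q(t)$, which is the part seen by $\ML$. Also, the target of $\varTheta$ is the Lubin--Tate spectrum at a point of the Shimura variety. The values of $\varTheta$ are global automorphic forms, but we do not lift the map itself to the global spectrum of topological automorphic forms.

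\section{Strict orientations of Lubin--Tate theory}\label{ltsect}

Fix $n\ge3$. Let $\F=\overline\F_2$, let $\W$ be its ring of Witt vectors with Frobenius~$\sigma$, and put $\K=\W[\frac12]$. Let $G_0$ be a one-dimensional formal group of height $n$ over~$\F$. Its universal deformation $G$ is defined over $R=\W[[u_1,\ldots,u_{n-1}]]$, with maximal ideal~$\m$.

For an algebraically closed field $\Bbbk\supset\F$, let $E(\Bbbk)$ be the Lubin--Tate spectrum of $G_0\otimes\Bbbk$. It is an $E_\infty$ ring, and $E_\infty$ maps between Lubin--Tate spectra of height $n$ correspond to maps of their formal groups over the residue fields~\cite{go-ho,luri}. The constructions below commute with the extension of scalars from $R$ to $\pi_0E(\Bbbk)$.

Choose a coordinate $x$ on $G$, with logarithm $t=x+\cdots$. We trivialise the module $\omega$ of invariant differentials by~$dt$; recall that $\pi_{2k}E(\F)=\omega^{\otimes k}$. A complex orientation of $E(\Bbbk)$ is then a coordinate $y=x+O(x^2)$, and its Hirzebruch series is $Q(t)=t/y(t)$.

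\subsection{Coherent forms}

\begin{construction}\label{isog}
We may write $[2](z)=z\langle2\rangle(z)$ with $\langle2\rangle(z)=2+u_1z+\cdots$. The ring $D=R[[z]]/\langle2\rangle(z)$ is a regular local domain, finite and free over~$R$. The point $h\in G(D)$ with coordinate $z$ generates the universal subgroup $H\subset G_D$ of order~$2$. The quotient $G_D/H$ is a deformation of $\sigma^*G_0$. It is classified by a $\sigma$-semilinear ring map $\varphi\colon R\to D$, and we obtain an isogeny
\[
  q\colon G_D\to\varphi^*G,\qquad \ker q=H,\qquad q(x)=\delta x+\cdots .
\]
Over $D/z=R/2$ the map $\varphi$ is the Frobenius and $q(x)=x^2$.

Let $\Rh$ be the completed localisation of $R$ at the prime~$2R$. By Hensel's lemma $\langle2\rangle(z)$ has a root in $2\Rh$, which gives an embedding $D\subset\Rh$. The map $\varphi$ extends to a lift of Frobenius on~$\Rh$. Since $\Rh$ is unramified and all finite extensions of $\K$ are totally ramified, $\K$ is algebraically closed in $\Rh[\frac12]$, and hence in $D[\frac12]$.
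\end{construction}

\begin{definition}
A $1$-form $\xi$ on $G$, possibly with a pole at the origin, is \emph{coherent} if
\[
  q^*\varphi^*\xi=\xi+T_h^*\xi,
\]
where $T_h$ is the translation by~$h$.
\end{definition}

We use the following part of Ando's criterion~\cite{ando,ahs}: if an orientation $y$ is strict, then $q^*\varphi^*y$ is a constant multiple of $y\cdot T_h^*y$. In particular, \emph{the form $d\log y$ is coherent for every strict orientation~$y$}. The next lemma is a version of Ando's uniqueness argument.

\begin{lemma}\label{uniq}
Let $g\in\pi_0E(\Bbbk)[[x]]$ satisfy $g(0)=1$ and $g\equiv1\bmod\m$. If $d\log g$ is coherent, then $g=1$.
\end{lemma}

\begin{proof}
Coherence says that $\varphi^*g$ is a constant multiple of the norm of $g$ along~$q$. Over the ring of full level-$2$ structures, factor $G\to G/G[2]$ into $n$ isogenies of degree~$2$ and apply this identity $n$ times. We get $\psi^*g=Ng/Ng(0)$, where $N$ is the norm along $G\to G/G[2]=\psi^*G$. The map $\psi$ is an automorphism of $\pi_0E(\Bbbk)$, because $G/G[2]\cong G$ is a universal deformation.

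Modulo $\m$ the isogeny $G\to G/G[2]$ is purely inseparable, so its trace vanishes modulo~$\m$. If $g\equiv1\bmod\m^r$ with $r\ge1$, then $Ng\equiv1+\Tr(g-1)\equiv1\bmod\m^{r+1}$. Hence $g\equiv1\bmod\m^{r+1}$, and the claim follows by induction.
\end{proof}

\begin{lemma}\label{lift}
There is an algebraically closed field $\Bbbk\supset\F$ such that every coordinate $\bar y=x+O(x^2)\in\F[[x]]$ on $G_0$ is the reduction of a strict orientation of~$E(\Bbbk)$.
\end{lemma}

\begin{proof}
By~\cite{bsy}, every nonzero $K(n)$-local $E_\infty$ ring maps to the Lubin--Tate spectrum of an algebraically closed field. We have $\pi_0(E(\F)\wedge\MU)=R[b_1,b_2,\ldots]$, where $x+\sum b_ix^{i+1}$ is the orientation coming from~$\MU$. Invert all elements which are nonzero modulo~$\m$, and then localise at $K(n)$. The result is nonzero, as its $\pi_0$ modulo $\m$ is $\F(b_1,b_2,\ldots)$. We obtain a strict orientation of some $E(\Bbbk)$ whose reduction is \emph{generic}, that is, its higher coefficients are algebraically independent over~$\F$.

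Enlarge $\Bbbk$ so that its transcendence degree is uncountable. The group $\operatorname{Aut}(\Bbbk/\F)$ acts on $E(\Bbbk)$ by $E_\infty$ maps, and it permutes the generic coordinates transitively. So every generic coordinate is the reduction of a strict orientation.

The space of strict orientations is a torsor under the space of infinite loop maps $BU\to GL_1E(\Bbbk)$, which act by multiplying Thom classes~\cite{abghr}. Therefore $y_1y_2/y_3$ is strict whenever $y_1,y_2,y_3$ are. Choose coordinates $\bar y_1,\bar y_2$ whose higher coefficients are jointly algebraically independent. Then $\bar y_3=\bar y_1\bar y_2/\bar y$ is also generic, and $\bar y=\bar y_1\bar y_2/\bar y_3$.
\end{proof}

\subsection{From coherent forms to orientations}
The following lemma is proved by Dwork's method.

\begin{lemma}\label{dwork}
If $\xi\in R[[x]]\,dx$ is coherent, then $\rho=\exp\int_0^x\xi$ belongs to $R[[x]]$.
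\end{lemma}

\begin{proof}
Since $R[\frac12]\cap\Rh=R$, we may work over~$\Rh$. There $\varPhi=q^*\varphi^*$ is a lift of Frobenius on $\Rh[[x]]$, and $z,\delta\in2\Rh$. Write $\xi=\sum_{i\ge1} a_ix^{i-1}dx$. By coherence,
\[
  \log\frac{\varPhi\rho}{\rho^2}=\int_0^x(T_h^*\xi-\xi)
  =\sum_{i\ge1}a_i\,\frac{(x+_Gz)^i-x^i-z^i}{i}.
\]
This lies in $2x\Rh[[x]]$, because $x+_Gz\equiv x\bmod2$. As $2^j/j!\in2\Z_2$ for $j\ge1$, we obtain
\begin{equation}\label{dw}
  \varPhi\rho-\rho^2\in2x\rho^2\Rh[[x]].
\end{equation}
The coefficient of $x$ in $\rho$ is $a_1\in R$. Let $r$ be the coefficient of $x^m$ with $m\ge2$, and assume that the lower coefficients are integral. Comparing the coefficients of $x^m$ in~\eqref{dw} gives $\varphi(r)\delta^m-2r\in2\Rh$. Here $\delta^m\in4\Rh$ and $\varphi$ preserves the valuation, so $r\in\Rh$.
\end{proof}

\begin{theorem}\label{crit}
Let $\xi=(a_1+a_2x+\cdots)\,dx$ be a coherent form over $R$ such that $[-1]^*\xi=-\xi$ and $a_1\notin2R$. Then there is a strict orientation $\MU\to E(\Bbbk)$ whose Hirzebruch series satisfies
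\[
  \frac{Q(t)}{Q(-t)}=\exp\int_0^t\xi .
\]
\end{theorem}

\begin{proof}
The series $\rho$ of Lemma~\ref{dwork} satisfies $\rho\cdot[-1]^*\rho=1$. Hence $\rho(h)=\pm1$ in the domain~$D$. If $\rho(h)=1$, then $\rho-1$ is divisible by $x\langle2\rangle(x)$, which contradicts $a_1\notin2R$. So $1+\rho$ is divisible by $\langle2\rangle(x)$, and the quotient has constant term~$1$. The series $x-[-1](x)$ is a unit multiple of $[2](x)$. It follows that
\[
  y_0=\frac{x-[-1](x)}{1+\rho}=x+O(x^2)
\]
is a coordinate over~$R$. It satisfies $-[-1]^*y_0/y_0=\rho$.

By Lemma~\ref{lift} there is a strict orientation $y\equiv y_0\bmod\m$. Put $\rho'=-[-1]^*y/y$, so that $\rho'=Q(t)/Q(-t)$. The forms $d\log y$ and $[-1]^*d\log y$ are coherent, and therefore so is $d\log(\rho'/\rho)$. Since $\rho'\equiv\rho\bmod\m$, Lemma~\ref{uniq} gives $\rho'=\rho$.
\end{proof}

\section{Theta functions on the Lubin--Tate formal group}\label{thsect}

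\subsection{The Shimura variety}
Let $\cO=\Z[\vp]$, where $\vp=\frac{1+\sqrt{-7}}2$. We have
\[
  \vp+\vb=1,\qquad\vp\vb=2.
\]
Embed $\cO$ in $\Z_2$ so that $\vp$ is even and $\vb$ is a unit, and fix an embedding $\K\subset\C$. Polarisations $\lambda$ of an abelian scheme with an action of $\cO$ are always assumed to satisfy $\lambda\alpha=\bar\alpha^\vee\lambda$ for $\alpha\in\cO$. If $\lambda$ is principal, then $A[2^\infty]=A[\vp^\infty]\times A[\vb^\infty]$, and the two factors are isotropic and dual to each other.

Let $\mathcal M$ be the moduli scheme over $\W$ of principally polarised abelian schemes of dimension $n$ with an action of $\cO$ and a level-$3$ structure, such that $A[\vp^\infty]$ has dimension~$1$. Then $\Lie A$ has a line summand on which $\cO$ acts through $\cO\subset\W$. Denote its dual by~$\omega$. We need three standard facts, see~\cite{kott,be-la,ba-bo}.
\begin{itemize}
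\item[--] The scheme $\mathcal M$ is smooth of relative dimension $n-1$. Its generic fibre is defined over $\Q(\sqrt{-7})$, and each component of $\mathcal M(\C)$ is an arithmetic quotient $\varGamma\backslash X$ of the complex ball~$X$.
\item[--] By the Serre--Tate theorem, the deformations of a point $A_0\in\mathcal M(\F)$ are the same as those of $A_0[\vp^\infty]$.
\item[--] The Baily--Borel compactification of $\varGamma\backslash X$ is normal, with boundary of codimension $n-1\ge2$. Hence holomorphic sections of algebraic line bundles on $\varGamma\backslash X$ are algebraic, and holomorphic functions are constant. We refer to this as \emph{Koecher's principle}.
\end{itemize}

\begin{lemma}
There is $A_0\in\mathcal M(\F)$ such that $A_0[\vp^\infty]$ is connected.
\end{lemma}

\begin{proof}
Choose a totally real field $K_0$ of degree $n$ in which $2$ is inert and $7$ is unramified. Put $K=K_0(\sqrt{-7})$, and choose a CM type containing exactly one extension of $\cO\subset\C$. A principal polarisation of the complex torus defined by an ideal $\mathfrak a$ of $K$ is given by $\Tr(bx\bar y/\sqrt{-7})$, where $b\in K_0$ has prescribed signs and $b\,\mathfrak d_{K_0}N_{K/K_0}\mathfrak a=(1)$. Such $\mathfrak a$ and $b$ exist: the extension $K/K_0$ ramifies at a finite prime, so the norm maps onto the narrow class group of~$K_0$.

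This abelian variety has potentially good reduction. Let $A_0$ be its reduction at a place over~$\vp$. The group $A_0[\vp^\infty]$ has dimension $1$ and height~$n$. It carries an action of $\cO_{K_0}\otimes\Z_2$, a domain of rank~$n$. So the height of its connected part is a positive multiple of~$n$.
\end{proof}

From now on $G_0=A_0[\vp^\infty]$, and $S$ is the connected component of $\mathcal M$ containing~$A_0$. Its completed local ring at $A_0$ is~$R$, and $G=A[\vp^\infty]$ for the universal abelian scheme $A$ over~$R$. The variety $S_\K$ is geometrically connected, since it is connected and has a rational point.

\subsection{The forms $\vartheta_k$}
All line bundles on abelian schemes are rigidified at the origin, so isomorphisms between them are unique.

\begin{construction}\label{bundle}
For an abelian scheme $B$ with an action of $\cO$ and a polarisation $\lambda$, put
\[
  L_B=(1,\lambda\vp)^*\mathcal P,
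\]
where $\mathcal P$ is the Poincar\'e bundle. This line bundle is symmetric. It induces the polarisation $\lambda\vp+(\lambda\vp)^\vee=\lambda(\vp+\vb)=\lambda$. Its formation commutes with pullback along $\cO$-linear isogenies. In particular, $\vp^*L_B\cong\vb^*L_B$, since $\vp^*\lambda=2\lambda=\vb^*\lambda$.

Suppose that the base is $R$ or $D$ and that $B[\vp^\infty]$ is a one-dimensional formal group. On this formal group $L_B$ has a unique trivialisation $\tau_B$ which extends the rigidification and satisfies
\begin{equation}\label{tau}
  \vp^*\tau_B=\vb^*\tau_B .
\end{equation}
Indeed, let $\tau_0$ be any trivialisation extending the rigidification, and write $\vp^*\tau_0=r\cdot\vb^*\tau_0$. Put $\beta=\vp/\vb\in2\Z_2$. Then $g\tau_0$ satisfies~\eqref{tau} exactly when $g=[\vb^{-1}]^*r\cdot[\beta]^*g$. The only solution with $g(0)=1$ is the convergent product $\prod_{i\ge0}[\beta^i\vb^{-1}]^*r$. By uniqueness, $\tau_B$ commutes with pullback along $\cO$-linear isogenies.

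In characteristic zero, \eqref{tau} likewise defines a unique trivialisation on the formal subgroup tangent to $\omega^{-1}\subset\Lie A$. Here one solves for $\log g$ term by term, using $\vp^i\ne\vb^i$ for $i\ge1$. The two trivialisations agree over $R[\frac12]$.
\end{construction}

Write $L=L_A$ and $\tau=\tau_A$. The polarisation of $A$ is principal, so
\[
  \varLambda=H^0(A,L)\otimes\omega
\]
is a line bundle on~$\mathcal M$. We regard a section $\eta=\theta\otimes dt$ of $\varLambda$ as the $1$-form $(\theta/\tau)\,dt$ on the formal group.

\begin{proposition}\label{eps}
The line bundle $\varLambda^{\otimes8}$ has a generator $\varepsilon$ on $S_\K$, unique up to~$\K^\times$.
\end{proposition}

\begin{proof}
Let $\omega_A=\omega\oplus\omega'$ be the dual of $\Lie A$. The transformation formula for the Riemann theta function has multiplier an eighth root of unity, so $H^0(A,L)^{\otimes8}\otimes(\det\omega_A)^{\otimes4}$ is trivial on $S(\C)$; see~\cite[\S8.6]{bi-la} or~\cite{more}. One of the two $\cO$-eigenspaces of the Hodge filtration is
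\[
  0\to\omega'\to V\to\omega^{-1}\to0,
\]
where $V$ is the flat bundle of the standard representation of~$\varGamma$. Determinants of elements of $\varGamma$ lie in $\cO^\times=\{\pm1\}$ and are congruent to $1$ modulo~$3$. Hence $\det V$ is trivial and $\det\omega_A\cong\omega^{\otimes2}$. So $\varLambda^{\otimes8}$ is holomorphically trivial. By Koecher's principle $H^0(S_\K,\varLambda^{\otimes8})\otimes_\K\C$ is one-dimensional and is spanned by a generator.
\end{proof}

\begin{definition}
Let $S'\to S_\K$ be the finite \'etale cover parametrising the generators $\eta$ of $\varLambda$ with $\eta^{\otimes8}=\varepsilon$. A \emph{Picard modular form of weight~$k$} is a section of $\omega^{\otimes k}$ on a connected component of~$S'$. The forms $\vartheta_k$ are defined by expanding the tautological generator:
\begin{equation}\label{vartheta}
  \eta=\sum_{k\ge1}\vartheta_k\,\frac{t^{k-1}}{(k-1)!}\,dt .
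\end{equation}
\end{definition}

\begin{remark}
Over $\C$ these are holomorphic automorphic forms for a subgroup of $\varGamma$ of index dividing~$8$. The trivialisation given by the Appell--Humbert factor of automorphy is functorial, so it satisfies~\eqref{tau} and restricts to~$\tau$. Thus, if $Z$ is the period matrix of $A$ and $\mathbf m$ is the characteristic of~$L$, then
\[
  \sum_{k\ge1}\vartheta_k\frac{t^{k-1}}{(k-1)!}
  =\exp\Bigl(\frac\pi2\,t^2\,v^{\mathsf T}(\operatorname{Im}Z)^{-1}v\Bigr)\,\theta[\mathbf m](tv,Z)
\]
for a suitable holomorphic generator $v$ of the line $\omega^{-1}\subset\C^n$ over~$X$.
\end{remark}

\begin{lemma}\label{nonzero}
Let $\theta$ be a generator of $H^0(A,L)$ over~$R$. Then $\theta(0)\notin2R$, and the function $\theta/\tau$ on $G$ is even.
\end{lemma}

\begin{proof}
The symmetry of $L$ acts on $L|_{A[2]}$ by a function $e_*\colon A[2]\to\mathbb G_m$. It satisfies
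\begin{equation}\label{quad}
  e_*(a+b)=e_*(a)\,e_*(b)\,e_2(a,b),
\end{equation}
where $e_2$ is the Weil pairing. This holds in characteristic zero by~\cite{mumf}, and over $R$ by flatness. The isomorphism $\vp^*L\cong\vb^*L$ gives $e_*(\vp a)=e_*(\vb a)$. As $\vp+\vb=1$, it follows that $e_*=1$ on $A[\vp]$ and on~$A[\vb]$.

Now pass to a geometric generic point of $\Spec R/2$, where $A$ is ordinary. Let $I\cong\mu_2^n$ be the kernel of Frobenius. It is isotropic and is the product of its intersections with $A[\vp]$ and $A[\vb]$. Hence $e_*=1$ on~$I$.

The section $\theta^2$ of $L^2$ is a pullback along Frobenius, so it is fixed by a lift of $I$ to the theta group of~$L^2$. Its translates by the $2^n$ geometric points $a$ of $A[2]$ are eigenvectors of $I$ with the distinct characters $e_2(a,\cdot)$. So they form a basis of $H^0(A,L^2)$. Since $L^2$ has no base points, $\theta(a)\ne0$ for some~$a$.

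The symmetry acts on $\theta$ by $\pm1$, which is $1$ in characteristic~$2$. Therefore $e_*=1$ on the local scheme $a+I$. By~\eqref{quad}, the character $e_2(a,\cdot)$ of $I$ is trivial, so $a=0$. This proves $\theta(0)\notin2R$.

In particular $\theta(0)\ne0$, so the symmetry acts on $\theta$ by $+1$ over~$R$. It also preserves $\tau$, by uniqueness.
\end{proof}

\subsection{The distribution relation}

\begin{construction}\label{hecke}
Let $H\subset A[\vp]$ be a finite flat subgroup of order~$2$, with annihilator $H^\perp\subset A[\vb]$. Put $B=A/H^\perp$ and $A'=A/(H\times H^\perp)$. The subgroup $H\times H^\perp$ is maximal isotropic in $A[2]$, so $2\lambda$ descends to a principal polarisation $\lambda'$ of~$A'$. With the induced action and level structure, $A'$ is a point of~$\mathcal M$. There are isogenies of degree~$2$
\[
  A\xleftarrow{\ a\ }B\xrightarrow{\ b\ }A',
\]
where $b$ is the projection and the composite $A\to B\xrightarrow{a}A$ is~$\vb$. The kernel of $b$ is $H$, and the kernel of $a$ is its Cartier dual $A[\vb]/H^\perp$. We have $a^*\lambda=b^*\lambda'$, since both pull back to $2\lambda$ on~$A$. Hence $a^*L_A=L_B=b^*L_{A'}$. In characteristic zero we define
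\[
  \mathfrak t\colon\varLambda_A\to\varLambda_{A'},\qquad
  \theta\otimes dt\mapsto\Tr_b(a^*\theta)\otimes(b^*)^{-1}a^*dt .
\]

For the universal subgroup over $D$, the group $H\times H^\perp$ specialises to the kernel of Frobenius on~$A_0$. So $A'$ is a deformation of $\sigma^*A_0$ with $A'[\vp^\infty]=G/H$, and $A'=\varphi^*A$ by the Serre--Tate theorem. The projection $A\to B$ identifies $G$ with $B[\vp^\infty]$. Under this identification $a$ restricts to $[\vb]$ and $b$ restricts to~$q$.
\end{construction}

\begin{lemma}\label{trace}
For every generator $\eta$ of $\varLambda$ over $R$ there is a unit $c\in D^\times$ such that $\mathfrak t(\eta)=c\,\varphi^*\eta$ and
\begin{equation}\label{rel}
  (1+T_h^*)[\vb]^*\eta=c\,q^*\varphi^*\eta .
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=\theta\otimes dt$ and $\theta'=\varphi^*\theta$. Define $c_1,c_2\in D$ by
\[
  \Tr_b(a^*\theta)=c_1\theta',\qquad\Tr_a(b^*\theta')=c_2\theta .
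\]

We first show that $c_1c_2=2$, working at a geometric generic point of $\Spec D$. On $H^0(B,L_B)$ we have $b^*\Tr_b=1+U$ and $a^*\Tr_a=1+V$, where $U$ and $V$ are the involutions giving descent along $b$ and~$a$. The kernel of the polarisation of $B$ is $\ker a\times\ker b$. Its commutator pairing is nondegenerate, so $UV=-VU$. As $V$ fixes $a^*\theta$, we get $(1+V)(1+U)a^*\theta=2a^*\theta$. This is the required identity.

By~\cite{ta-oo}, the dual group schemes $\ker b$ and $\ker a$ are the spectra of $D[y]/(y^2-\delta_iy)$, $i=1,2$, with $\delta_1\delta_2=\pm2$. The trace of the $i$-th algebra takes values in $\delta_iD$. The maps $b$ and $a$ are torsors under these group schemes. By flat descent their traces are divisible by $\delta_1$ and $\delta_2$ respectively, so $c_i\in\delta_iD$. Together with $c_1c_2=2$, this shows that $c_1D=\delta_1D$. Moreover $\delta_1D=\delta D$, because $D/\delta_1$ and $D/\delta$ are both the cotangent module of~$H$. So $c=\vb c_1/\delta$ is a unit, and $\mathfrak t(\eta)=c\,\varphi^*\eta$.

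Finally, restrict the identity $b^*\Tr_b(a^*\theta)=c_1b^*\theta'$ to $G$ and divide it by $a^*\tau_A=\tau_B=b^*\tau_{A'}$. For $f=\theta/\tau$ we obtain $(1+T_h^*)[\vb]^*f=c_1\,q^*\varphi^*f$. Since $[\vb]^*dt=\vb\,dt$ and $q^*\varphi^*dt=\delta\,dt$, this is~\eqref{rel}.
\end{proof}

It remains to choose $\eta$ so that $c$ is constant.

\begin{lemma}\label{square}
Let $g\in R^\times$. If $\varphi(g)/g\in\W^\times\cdot(\Rh^\times)^2$, then $g\in\W^\times\cdot(R^\times)^2$.
\end{lemma}

\begin{proof}
We have $\varphi(g)/g\equiv g\bmod2$. So $g$ is a square in the fraction field of $R/2$, and hence in $R/2$. Dividing by a square, we may assume $g=1+2w$. Then
\[
  \varphi(g)/g\equiv1+2(w^2+w)\bmod4 .
\]
Write the left side as $\mu y^2$ with $\mu\in\W^\times$. Then $y$ is constant modulo~$2$, so $\mu y^2$ is constant modulo~$4$. Thus $w^2+w$, and therefore $w$, is constant modulo~$2$. We conclude that $g\in\W^\times(1+4R)$. Every element of $1+4R$ is a square, since $y\mapsto y^2+y$ is surjective on $R$ by Hensel's lemma.
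\end{proof}

\begin{theorem}\label{dist}
There is a generator $\eta$ of $\varLambda$ over $R$ such that $\eta^{\otimes8}\in\K^\times\varepsilon$. For this generator, relation~\eqref{rel} holds with $c\in\W^\times$.
\end{theorem}

\begin{proof}
Start with any generator~$\eta$. After multiplying $\varepsilon$ by a power of~$2$, we have $\varepsilon=g\,\eta^{\otimes8}$ with $g\in R^\times$.

The subgroups $H\subset A[\vp]$ of order $2$ are parametrised by a finite \'etale cover of~$S_\K$. Let $Y$ be its component which receives the map from $\Spec D[\frac12]$. The family $A'$ maps $Y$ to $\sigma^*S_\K$. So $\mathfrak t^{\otimes8}(\varepsilon)=\mu\,\sigma^*\varepsilon$ for a regular function $\mu$ on~$Y$. By Koecher's principle $\mu$ is algebraic over~$\K$, and so its image in $D[\frac12]$ lies in~$\K$. Pulling back to $D[\frac12]$ and using Lemma~\ref{trace}, we find
\begin{equation}\label{c8}
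  g\,c^8=\mu\,\varphi(g),\qquad\mu\in\W^\times .
\end{equation}

By Lemma~\ref{square}, $g\in\W^\times g_1^2$ for some $g_1\in R^\times$. The square of $\varphi(g_1)/(g_1c^4)$ is constant. Since $\K$ is algebraically closed in $D[\frac12]$, we get $\varphi(g_1)/g_1\in\W^\times c^4$. Repeating the argument twice gives $g\in\W^\times f^8$ with $f\in R^\times$. Replace $\eta$ by $f\eta$. Then $g$ becomes constant, and~\eqref{c8} shows that $c^8$, and hence $c$, is constant.
\end{proof}

We rescale $\varepsilon$ so that $\eta^{\otimes8}=\varepsilon$. Then $\eta$ defines a flat map $\Spec R[\frac12]\to S'$. Pullback along this map embeds the Picard modular forms of weight $k$ on the corresponding component in $\pi_{2k}E(\F)[\frac12]$, and we identify the forms with their images. In particular, \eqref{vartheta} holds on~$G$. By Lemma~\ref{nonzero}, $\vartheta_k=0$ for even $k$, and $\vartheta_1\notin2R$.

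\section{The theta genus and $c_1$-spherical bordism}\label{gensect}

\subsection{Lagrangian bordism and its theta genus}
The space $\Sp/U$ has only even cells. Its homology $H_*(\Sp/U;\F_2)$ is polynomial on generators of degrees $2,6,10,\ldots$, and $H^*(\Sp/U;\Q)=\Q[\ch_1,\ch_3,\ldots]$, the even components of the Chern character being zero. Let $P=\F_2[\zeta_1^2,\zeta_2^2,\ldots]$ be the algebra of squares in the dual Steenrod algebra. We include a proof of the following known fact.

\begin{proposition}\label{orient}
The spectrum $\ML_{(2)}$ is complex orientable.
\end{proposition}

\begin{proof}
The image of $H_*(\ML;\F_2)$ in the dual Steenrod algebra lies in $P$ and contains~$\zeta_1^2$. It is closed under Dyer--Lashof operations, so it equals $P$ by Steinberger's formula $Q^{2^i}\zeta_i=\zeta_{i+1}$~\cite[Chapter~III]{bmms}. By the Milnor--Moore theorem, the comodule $H_*(\ML;\F_2)$ is a sum of even suspensions of~$P$. The Adams spectral sequence is therefore concentrated in even degrees, and so is $\pi_*\ML_{(2)}$.
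\end{proof}

\begin{theorem}\label{main}
For every $n\ge3$ there are an algebraically closed field $\Bbbk\supset\F$, units $\varOmega_k\in\W^\times$ and a strict orientation $\MU\to E(\Bbbk)$ such that
\[
  \frac{Q(t)}{Q(-t)}=\exp\sum_{k\text{ odd}}\varOmega_k\vartheta_k\frac{t^k}{k!}.
\]
Its restriction $\varTheta\colon\ML\to E(\Bbbk)$ has the following properties.
\begin{itemize}
\item[(a)] For $[M]\in\ML_{2m}$, the genus $\varTheta[M]$ is the Picard modular form
\[
  \Bigl\langle\exp\Bigl(\frac12\sum_{k\text{ odd}}\varOmega_k\vartheta_k\ch_k(\mathcal TM)\Bigr),[M]\Bigr\rangle
\]
of weight~$m$.
\item[(b)] The values of $\varTheta$ span the algebra $\K[\vartheta_1,\vartheta_3,\ldots]$, which has transcendence degree $n$ over~$\K$.
\end{itemize}
\end{theorem}

\begin{proof}
The action of $\Z_2^\times$ on $1$-forms on $G$ by $[a]^*$ is continuous, so it extends to the Iwasawa algebra $\W[[\Z_2^\times]]$. It commutes with $T_h^*$, $q^*$ and~$\varphi^*$. Take $\eta$ and $c$ from Theorem~\ref{dist}. We claim that there is a unit $\varXi\in\W[[\Z_2^\times]]$ with
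\begin{equation}\label{Xi}
  \sigma(\varXi)=c\,[\vb^{-1}]\,\varXi .
\end{equation}
Indeed, $\W[[\Z_2^\times]]$ is a complete local ring with residue field~$\F$. The equation is solvable in~$\F^\times$. A solution lifts modulo successive powers of the maximal ideal, because $\sigma-1$ is surjective on~$\F$.

Put $\xi=\varXi\eta$. By~\eqref{rel} and~\eqref{Xi},
\[
  (1+T_h^*)\xi=c\,[\vb^{-1}]\,\varXi\,q^*\varphi^*\eta=\sigma(\varXi)\,q^*\varphi^*\eta=q^*\varphi^*\xi ,
\]
so $\xi$ is coherent. Let $\varOmega_k\in\W^\times$ be the image of $\varXi$ under the ring map $[a]\mapsto a^k$. Since $[a]^*t=at$, we have
\[
  \xi=\sum_{k\text{ odd}}\varOmega_k\vartheta_k\frac{t^{k-1}}{(k-1)!}\,dt .
\]
Hence $[-1]^*\xi=-\xi$, and the leading coefficient $\varOmega_1\vartheta_1$ is not in~$2R$. Theorem~\ref{crit} now gives the required orientation.

The even terms of $\log Q(t)$ do not contribute to the genus of a class in~$\ML_*$. This proves~(a).

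The numbers $\langle\ch_{k_1}\cdots\ch_{k_r},[M]\rangle$ with odd $k_i$ form a basis of the dual of $\ML_*\otimes\Q$. So the values of $\varTheta$ span $\K[\vartheta_1,\vartheta_3,\ldots]$. This algebra has transcendence degree at most $\dim S'+1=n$. For the opposite inequality, choose a ring map $\BP\to\ML_{(2)}$ by Proposition~\ref{orient}. Write $\varTheta(v_i)=w_i\beta^{2^i-1}$, where $\beta$ generates~$\omega$. As $G$ is the universal deformation, $w_n$ is a unit and $R=\W[[w_1,\ldots,w_{n-1}]]$. We can choose $\beta$ so that $w_n=1$. It follows that $\varTheta(v_1),\ldots,\varTheta(v_n)$ are algebraically independent over~$\K$.
\end{proof}

For example, $\varTheta[\C P^1]=\varOmega_1\vartheta_1$. So a multiple of the theta constant lifts the Hasse invariant.

By the May nilpotence theorem~\cite{mnn}, a strict genus of positive finite height cannot kill a nonzero bordism class of dimension zero. In positive dimensions the situation is different at every height.

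\begin{corollary}\label{kernel}
For every $n\ge3$ there is a nonzero class $[M]\in\MU_*$ which is killed by a strict orientation of a Lubin--Tate spectrum of height $n$ at the prime~$2$. In particular, the $E_\infty$ quotient of $\MU$ by $[M]$ is not $K(n)$-acyclic.
\end{corollary}

\begin{proof}
Choose $\varOmega\in\W^\times$ with $\sigma\varOmega=\vb^{-1}\varOmega$. By~\eqref{Xi}, the elements $r_k=\varOmega_k/(\varOmega_1\varOmega^{k-1})$ are fixed by $\sigma$, so they lie in~$\Z_2^\times$. We may multiply $\varXi$ by any element of $1+2\Z_2[[\Z_2^\times]]$. The characters $a\mapsto a^k$ are linearly independent, so this allows us to multiply finitely many $\varOmega_k$ by arbitrary elements of $\Z_2$ close enough to~$1$. Hence we may assume that $r_k\in\Q$ for all odd $k\le2n+5$.

The ratios $\vartheta_k/\vartheta_1$ do not depend on the choice of~$\eta$. They are rational sections of powers of $\omega$ on the model of $\mathcal M_\K$ over $\Q(\sqrt{-7})$, so they lie in a field of transcendence degree at most $n$ over~$\Q$. Adjoining $\varOmega$ and $\varOmega_1\vartheta_1$, we see that the $n+3$ elements $\varOmega_k\vartheta_k$ with odd $k\le2n+5$ satisfy a nontrivial polynomial relation over~$\Q$. We may take it weighted homogeneous. By Theorem~\ref{main}\,(a), the genus vanishes on a nonzero element of $\ML_*\otimes\Q\subset\MU_*\otimes\Q$. It remains to clear denominators, as $\pi_*E(\Bbbk)$ has no torsion.
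\end{proof}

\subsection{Strict multiplications on $W$}
The spectrum $W$ is the $\MSU$-module $\MSU\wedge\varSigma^{-2}\C P^2$, and $W_4$ is infinite cyclic with generator $y=9[\C P^1]^2-8[\C P^2]$. Chernykh and Panov~\cite{ch-pa} proved that the $SU$-bilinear multiplications on $W$ with the standard unit are
\begin{equation}\label{mult}
  a*b=ab+\bigl(2[\C P^1]^2-2[\C P^2]-jy\bigr)\,\partial a\,\partial b,\qquad j\in\Z,
\end{equation}
where $\partial$ takes the submanifold dual to~$c_1$. They also showed that each of them is homotopy associative, homotopy commutative and complex orientable.

\begin{lemma}\label{poly}
Let $T$ be a connective, $2$-local, complex orientable, homotopy commutative ring spectrum of finite type. Suppose that $H_*(T;\F_2)$ is polynomial on generators of positive even degrees. Then $T$ is determined, as a ring spectrum in the homotopy category, by the degrees of these generators.
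\end{lemma}

\begin{proof}
A ring map $\BP\to T$ makes $P=H_*(\BP;\F_2)$ a retract of the comodule algebra $H_*(T;\F_2)$. Hence $H_*(T;\F_2)\cong P\otimes C$, where $C$ is the algebra of primitives. The generators of $P$ remain linearly independent modulo decomposables, so $C$ is polynomial, on generators of the remaining degrees. The Adams spectral sequence of $T$ is concentrated in even degrees and collapses. So the generators of $C$ lift to classes $y_i\in\pi_*T$. Let $S^0[y_1,y_2,\ldots]$ be the wedge of even spheres indexed by the monomials in the~$y_i$, with its evident multiplication. The resulting ring map $\BP\wedge S^0[y_1,y_2,\ldots]\to T$ is an isomorphism on mod~$2$ homology, and therefore an equivalence.
\end{proof}

\begin{construction}
The functor $V\mapsto S^{V\oplus V}$ on quaternionic inner product spaces is symmetric monoidal. Its Thom spectrum
\[
  N=\bigvee_{m\ge0}B\Sp(m)^{V\oplus V}
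\]
is an $E_\infty$ ring, graded by~$m$. The projection onto the summand $m=0$ is an $E_\infty$ map $N\to S^0$. The algebra $H_*\bigl(\coprod B\Sp(m);\F_2\bigr)$ is polynomial on a basis of $H_*(B\Sp(1);\F_2)$. By the Thom isomorphism, $H_*(N;\F_2)$ is polynomial on generators of degrees $8,12,16,\ldots$.
\end{construction}

\begin{theorem}\label{Wthm}
For every multiplication~\eqref{mult} there is an equivalence of ring spectra
\[
  W_{(2)}\simeq(\ML\wedge N)_{(2)} .
\]
Hence the multiplication lifts to an $E_\infty$ structure on $W_{(2)}$ which has $\ML_{(2)}$ as a retract. For every $n\ge3$ there is an $E_\infty$ map from $W_{(2)}$ to a Lubin--Tate spectrum of height $n$ which sends $W_{2m}$ to Picard modular forms of weight~$m$.
\end{theorem}

\begin{proof}
The algebra $H_*(\MSU;\F_2)$ is polynomial on generators $z_2,z_3,\ldots$ with $\deg z_i=2i$. Over it $H_*(W;\F_2)$ is free on $1$ and a class $z_1$ of degree~$2$, with $\mathit{Sq}^2_*z_1=1$. The Cartan formula gives $\mathit{Sq}^4_*(z_1^2)=1$. As $H_4(W;\F_2)$ is spanned by $z_2$, we get $z_1^2=z_2$. Thus
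\[
  H_*(W;\F_2)=\F_2[z_1,z_3,z_4,\ldots].
\]
The homology of $\ML\wedge N$ is polynomial on generators of degrees $2,6,10,\ldots$ and $8,12,16,\ldots$. These are the same degrees. Both spectra are complex orientable at~$2$, so Lemma~\ref{poly} gives the equivalence.

The augmentation of $N$ gives the retraction onto $\ML_{(2)}$. Its composite with $\varTheta$ is the required map.
\end{proof}

We do not claim that the forgetful map $\MSU\to W_{(2)}$ is an $E_\infty$ map for this structure. The localisation in Theorem~\ref{Wthm} cannot be removed:

\begin{proposition}\label{three}
No multiplication~\eqref{mult} lifts to an $E_\infty$ structure on $W_{(3)}$.
\end{proposition}

\begin{proof}
The spectrum $W_{(3)}$ is a wedge of suspensions of the $3$-primary Brown--Peterson spectrum, so it is not $K(2)$-acyclic. If it were an $E_\infty$ ring, then by~\cite{bsy} it would map to a Lubin--Tate spectrum $E$ of height $2$ at the prime~$3$. Since $W$ is complex orientable, the class $v_1\in\pi_4E/3$ comes from $W_4\otimes\Z_{(3)}$. Therefore, after trivialising $\pi_2E$, the elements $3$ and $y$ form a regular system of parameters of $\pi_0E$. In particular $y$ is a prime of this factorial ring which divides no nonzero integer. But $\partial[\C P^1]=2$, so~\eqref{mult} gives $[\C P^1]*[\C P^1]=(1-4j)y$. This element is divisible by $y$ exactly once and cannot be a square, a contradiction.
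\end{proof}

\end{document}
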